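\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Nr}{\mathrm{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\house}[1]{\overline{|#1|}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\var}{var}

\title{The lifting problem for universal quadratic forms in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that exactly three totally real number fields have a universal quadratic form with rational integer coefficients: $\Q$, $\Q(\sqrt5)$, and $\Q(\zeta_7+\zeta_7^{-1})$. This solves the lifting problem of Kala--Yatsyna for $\Z$-forms, with no restriction on the degree of the field or the rank of the form. The main tool is a structure theorem for the totally positive integers in such a field, which forces every nonzero nonunit to have large norm. As a consequence, we find all totally real fields of odd discriminant in which every totally positive multiple of $2$ is a sum of squares.
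\end{abstract}

\section{Introduction}

In 1945, Siegel \cite{Si} discovered that Lagrange's four-square theorem almost never survives the passage to a totally real number field $K$. Call a positive definite quadratic form \textit{universal over $K$} if it represents every totally positive integer of $K$. Maa{\ss} \cite{Ma} had shown that $x^2+y^2+z^2$ is universal over $\Q(\sqrt5)$, and Siegel proved that over any field besides $\Q$ and $\Q(\sqrt5)$, no number of squares is enough.

Can one do better with other \textit{$\Z$-forms}, that is, positive definite forms $\sum_{i\le j}a_{ij}X_iX_j$ with $a_{ij}\in\Z$? This is the \textit{lifting problem} of Kala--Yatsyna \cite{KY1}. They found a third field, $\Q(\zeta_7+\zeta_7^{-1})$, over which $x^2+y^2+z^2+w^2+xy+xz+xw$ is universal, and tentatively conjectured that there is no fourth. They verified this for quadratic fields, and for fields of degrees $3,4,5,7$ with principal codifferent. Kim--Lee \cite{KL} then settled all cubic and biquadratic fields, and Kala--Yatsyna \cite{KY3} reached degree $5$ by a computer search through millions of polynomials. Further, there are only finitely many examples in each fixed degree \cite{KKL,KY3} (see also \cite{KY2}). In this article, we prove the conjecture in full.

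\begin{theorem}\label{thm:main}
For a totally real number field $K$, the following are equivalent:

a) Some $\Z$-form is universal over $K$.

b) Each totally positive integer of $K$ is represented over $\co_K$ by some $\Z$-form.

c) $K$ is isomorphic to $\Q$, $\Q(\sqrt5)$, or $\Q(\zeta_7+\zeta_7^{-1})$.
\end{theorem}

The examples above give c) $\Rightarrow$ a), and a) $\Rightarrow$ b) is trivial, so our task is to prove b) $\Rightarrow$ c).

Kala--Yatsyna \cite[Theorem 1.1]{KY3} also listed the eight fields of degree at most $5$ in which all totally positive multiples of $2$ are sums of squares, and suggested that their list is complete in all degrees. Theorem \ref{thm:main} confirms this for fields in which $2$ is unramified.

\begin{corollary}\label{cor:two}
Let $K$ be a totally real number field of odd discriminant. All totally positive elements of $2\co_K$ are sums of squares in $\co_K$ if and only if $K$ is isomorphic to $\Q$, $\Q(\sqrt5)$, or $\Q(\zeta_7+\zeta_7^{-1})$.
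\end{corollary}

The approach of \cite{KY3} meets two obstacles in higher degrees. The double of a $\Z$-form in six or more variables need not be a sum of squares, and the candidate fields can no longer be enumerated. We overcome the first in Section \ref{s:3}, using the geometry of numbers: if $K$ satisfies b), then every totally positive nonunit is decomposable, or has the form $a^2+ab+b^2$, or is large with respect to every weighted trace. It follows that the integers of $K$ with all conjugates in $[-2,2]$ generate a subfield $E$ which is one of the three fields in c).

We then show that $K=E$. If not, take an integer $y\notin E$ with the least trace of $y^2$. Class field theory implies that $y+2$ and $y-2$ are not both units, so we obtain a small nonunit outside $E$. When $E=\Q$, this leads to a contradiction by a descent on traces (Section \ref{s:4}). In the other two cases, we use a descent on the norms of values of the binary form attached to the fifth or seventh roots of unity (Section \ref{s:5}).

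Several of our tools have a history. The choice of an element of minimal trace outside a subfield goes back to Siegel \cite{Si}, and it is also central to the recent proof of Kitaoka's conjecture by Kala--Kominers--Oller--Yatsyna \cite{KKOY}. The determinant estimate in Lemma \ref{lem:lattice} is standard in Kitaoka's theory of tensor products \cite[Chapter 7]{Ki}. Kala--Yatsyna \cite[Section 4]{KY1} applied that theory to weighted traces, together with a descent by square roots, and in particular proved Proposition \ref{prop:structure}a) in degrees up to $43$. The auxiliary functions in Section \ref{s:4} follow Smyth's method \cite{Sm}. We use no tables of number fields, and none of the known cases of b) $\Rightarrow$ c).

Two related questions are not answered here: the case of even discriminant in Corollary \ref{cor:two}, and the lifting problem over base fields other than $\Q$, studied in \cite{KKL}.

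\section{Generalities}\label{s:2}

Let $K$ be a totally real field of degree $d$, with embeddings $\sigma_1,\dots,\sigma_d$ and ring of integers $\co_K$. The totally positive integers form the set $\co_K^+$, and an element of $\co_K^+$ is \textit{decomposable} if it is a sum of two such elements. The \textit{house} of $x$ is $\house{x}=\max_i|\sigma_i(x)|$. We write $\zeta_n=e^{2\pi i/n}$, $K_n=\Q(\zeta_n+\zeta_n^{-1})$, and $\phi=(1+\sqrt5)/2$. The normalized trace and norm
\[\tau(x)=\tfrac1d\Tr_{K/\Q}(x),\qquad \nu(x)=|\Nr_{K/\Q}(x)|^{1/d}\]
do not depend on the field containing $x$. Totally positive $\alpha,\beta\in K$ satisfy $\nu(\alpha)\le\tau(\alpha)$ and $\nu(\alpha+\beta)\ge\nu(\alpha)+\nu(\beta)$.

A \textit{weight} is a vector $t\in\R_{>0}^d$; we view totally positive elements of $K$ as weights. Put
\[\tau_t(x)=\tfrac1d\sum_it_i\sigma_i(x),\qquad q_t(x)=\tau_t(x^2).\]
Then $\co_K$ is a lattice in the Euclidean space $(K\otimes\R,q_t)$. We denote its successive minima by $\lambda_1(t)\le\lambda_2(t)\le\cdots$. Throughout, the minima of a lattice are \textit{squared} lengths. For nonzero $z\in\co_K$ we have $\lambda_i(tz^2)\ge\lambda_i(t)$, as $z\co_K\subset\co_K$.

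We need the following bound for the Schur--Siegel--Smyth trace problem.

\begin{theorem}[McKee--Smyth \cite{MS}]\label{thm:MS}
A totally positive algebraic integer $\alpha$ satisfies $\tau(\alpha)>16/9$, unless its minimal polynomial is $X^4-7X^3+13X^2-7X+1$ or one of
\[X-1,\quad X^2-3X+1,\quad X^3-5X^2+6X-1,\quad X^4-7X^3+14X^2-8X+1.\]
\end{theorem}

The four displayed polynomials have all their roots in $(0,4)$.

\begin{lemma}\label{lem:five}
A $\Z$-form $Q$ in at most five variables has one of the shapes
\[\ell^2,\qquad \ell^2+\ell'^2,\qquad \ell^2+\ell\ell'+\ell'^2,\qquad \tfrac12(\ell_1^2+\dots+\ell_k^2),\]
with nonzero integral linear forms. In the third shape $\ell+\ell'\ne0$, and in the fourth $k\ge4$ and $\sum\ell_j$ is divisible by $2$.
\end{lemma}

\begin{proof}
By the theorem of Mordell and Ko \cite{Ko}, a positive definite form in at most five variables with integral Gram matrix is a sum of squares of integral linear forms. Thus $2Q=\sum_{j=1}^k\ell_j^2$ with $\ell_j\ne0$. In any such expression, $\sum\ell_j$ takes only even values.

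If $k=1$, then $2Q$ is a sum of four copies of $(\ell_1/2)^2$. If $k=2$, then $Q$ is the sum of the squares of $(\ell_1\pm\ell_2)/2$. If $k=3$, then $2Q$ is the sum of the squares of the four forms $(\ell_1\pm\ell_2\pm\ell_3)/2$. Either these are all nonzero, or $Q$ has the third shape.
\end{proof}

Recall that Hermite's constants satisfy $\gamma_r^r=\frac43,2,4,8,\frac{64}3,64,256$ for $r=2,\dots,8$ (see, e.g., \cite{Mar}). Blichfeldt's bound \cite{Bl} $\gamma_r\le\frac2\pi\Gamma(2+\frac r2)^{2/r}$ gives $\gamma_r\le r/4$ for $r\ge9$: one checks $r=9,10$ and passes from $r$ to $r+2$. Hence the numbers $\kappa_r=r/(\gamma_r\min(2,\gamma_r))$ satisfy
\[\kappa_r\ge2\ \text{ for } r\ge4,\qquad \kappa_6>2.16,\qquad \kappa_7>2.13.\]
For a $\Z$-form $Q=\sum a_{ij}X_iX_j$ and a tuple $v=(v_i)$ of vectors in a Euclidean space, let $Q[v]=\sum a_{ij}\,v_i\cdot v_j$.

\begin{lemma}\label{lem:lattice}
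Suppose that the $v_i$ generate a lattice of rank $r$ with successive minima $\lambda_1,\dots,\lambda_r$.

a) $Q[v]\ge\kappa_r(\lambda_1\cdots\lambda_r)^{1/r}$.

b) If $r\ge3$, then $Q[v]\ge2\lambda_1$.

c) $Q[v]\ge Q[Pv]$ for every orthogonal projection $P$.
\end{lemma}

\begin{proof}
After an integral substitution in $Q$, we may assume that $v$ is a basis of the lattice. Let $A$ and $B$ be the Gram matrices of $Q$ and $v$. Then $Q[v]=\operatorname{tr}(AB)\ge r(\det A\det B)^{1/r}$. We have $\det A\ge2^{-r}$ as $2A$ is integral, and $\det A\ge\gamma_r^{-r}$ as $\min Q\ge1$. Minkowski's second theorem gives $\det B\ge\gamma_r^{-r}\lambda_1\cdots\lambda_r$, which proves a).

Part b) follows from a) if $r\ge4$, and from Lemma \ref{lem:five} if $r=3$. For c), use $Q[v]=Q[Pv]+Q[v-Pv]$.
\end{proof}

\section{Integers represented by $\Z$-forms}\label{s:3}

\textit{From now on, $K\ne\Q$ is a field satisfying condition b) of Theorem \ref{thm:main}.} Every $\alpha\in\co_K^+$ can be written as
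\begin{equation}\label{eq:rep}
\alpha=Q(v_1,\dots,v_r),\qquad v_1,\dots,v_r\in\co_K\ \text{ linearly independent over }\Q,
\end{equation}
with a $\Z$-form $Q$: take any representation and pass to a basis of the $\Z$-module generated by its coordinates. In the space $(K\otimes\R,q_t)$ we then have $\tau_t(\alpha)=Q[v]$.

We call $\alpha\in\co_K^+$ \textit{heavy} if
\[\tau_t(\alpha)\ge\tfrac12\bigl(\lambda_1(t)+3\lambda_2(t)\bigr)\quad\text{for every weight }t.\]
In particular, a heavy element satisfies $\tau_t(\alpha)\ge2\lambda_1(t)$. We call $\alpha$ \textit{hexagonal} if $\alpha=a^2+ab+b^2$, where $a$, $b$, and $c=-a-b$ are nonzero elements of $\co_K$. In this case $a,b,c$ are the roots of $X^3-\alpha X-abc$, and
\begin{equation}\label{eq:hex}
2\alpha=a^2+b^2+c^2,\qquad \alpha^2=(ab)^2+(bc)^2+(ca)^2,\qquad 4\alpha^3=27(abc)^2+\Delta^2,
\end{equation}
where $\Delta=(a-b)(b-c)(c-a)$.

\begin{prop}\label{prop:structure}
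a) Every totally positive unit is a square, and so there are units of all signatures.

b) Every nonunit in $\co_K^+$ is decomposable, hexagonal, or heavy.

c) Every nonzero nonunit $x\in\co_K$ satisfies $\nu(x)\ge7^{1/3}=1.912\ldots$

d) Every nonzero nonunit $x\in\co_K$ satisfies $q_t(x)\ge3\lambda_1(t)$ for all weights $t$.
\end{prop}

\begin{proof}
We first show that the element $\alpha$ in \eqref{eq:rep} is a square, decomposable, hexagonal, or heavy.

For $r\le5$, Lemma \ref{lem:five} leaves only the case $2\alpha=y_1^2+\dots+y_k^2$ with $k\ge4$ and $y_j\ne0$. If two of the $y_j$ are proportional over $\Q$, then $\alpha-y_j^2$ is totally positive for the smaller of them, so $\alpha$ is decomposable. Otherwise $q_t(y_j)<\lambda_2(t)$ for at most one $j$, so $\alpha$ is heavy.

For $r\ge6$, fix $t$ and let $\lambda_1,\lambda_2$ be the first two minima of $\sum\Z v_i$. It suffices to show that $Q[v]\ge(\lambda_1+3\lambda_2)/2$. If $\lambda_1\ge\lambda_2/2$, this follows from Lemma \ref{lem:lattice}a), since $2s^{1/6}\ge(s+3)/2$ on $[\frac12,1]$ by concavity. If $\lambda_1\le\lambda_2/2$, project to the orthogonal complement of a shortest vector. The projected lattice has minimum at least $\lambda_2-\lambda_1/4$, so Lemma \ref{lem:lattice}b), c) gives $Q[v]\ge2\lambda_2-\lambda_1/2\ge(\lambda_1+3\lambda_2)/2$.

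Next, decomposable elements have $\nu(\alpha)\ge2$. So do heavy ones, since for $t=1/\alpha$ we have $\tau_t(\alpha)=1$ and $\lambda_1(t)\ge1/\nu(\alpha)$. For hexagonal $\alpha$, either $\Delta=0$ and $\alpha$ is three times a square, or $4\nu(\alpha)^3\ge27+1$ by \eqref{eq:hex}. This proves a), and shows that c) follows from b).

To finish b), we use induction on the norm. A nonunit square has the form $\alpha=u^2\beta^2$ with a unit $u$ and a nonunit $\beta\in\co_K^+$ of smaller norm. If $\beta$ is decomposable, then so is $\alpha$; by \eqref{eq:hex}, $\alpha$ is also decomposable if $\beta$ is hexagonal. If $\beta$ is heavy, then for each $t$ there is a nonzero $z\in\co_K$ with
\begin{equation}\label{eq:twice}
\tau_t(u^2\beta^2)=\tau_{tu^2\beta}(\beta)\ge2\tau_{tu^2\beta}(z^2)=2\tau_{t(uz)^2}(\beta),
\end{equation}
and so $\alpha$ is heavy.

For d), note that $\tau_t(\alpha)\ge\lambda_1(t)$ for all $\alpha\in\co_K^+$, by a), b), and induction on the trace. Write $x=u\beta$ with $u$ a unit and $\beta\in\co_K^+$. If $\beta$ is hexagonal, use \eqref{eq:hex}. Otherwise $\tau_t(\beta)\ge2\lambda_1(t)$ for all $t$, and \eqref{eq:twice} applies again to give $q_t(x)\ge4\lambda_1(t)$.
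\end{proof}

\begin{corollary}\label{cor:cft}
If $b,c\in\co_K$ and $b^2-4c$ is a unit, then it is a square.
\end{corollary}

\begin{proof}
The splitting field of $X^2-bX+c$ over $K$ is unramified at all finite places. By Proposition \ref{prop:structure}a), the narrow and ordinary Hilbert class fields of $K$ coincide, so the splitting field is totally real. Thus the unit $b^2-4c$ is totally positive, and hence a square.
\end{proof}

Let $E$ be the subfield of $K$ generated by all $x\in\co_K$ with $\house{x}\le2$.

\begin{lemma}\label{lem:E}
The field $E$ is $\Q$, $K_5$, or $K_7$. Moreover, $K$ contains no root of $X^4-X^3-3X^2+X+1$ or of $X^4-7X^3+13X^2-7X+1$.
\end{lemma}

\begin{proof}
In each case to be excluded, we exhibit an integer with $1<\nu<7^{1/3}$. By Kronecker's theorem, an integer of $K$ with house at most $2$ generates a field $K_n$. Let $m\mid n$ and $\zeta=\zeta_m$.

If $m\ge8$ is a power of a prime $\ell$, then $\nu(2-\zeta-\zeta^{-1})=\ell^{2/\varphi(m)}\le11^{1/5}$. If $m=\ell k$, where $\ell$ is an odd prime and $k$ is $4$ or a different odd prime, then $(\zeta^k-\zeta^{-k})/(\zeta-\zeta^{-1})$ has $\nu=\ell^{1/(\ell-1)}\le\sqrt3$. Hence $n\in\{1,\dots,7,10,14\}$, and $K_n$ is $\Q$, $K_5$, or $K_7$. The sextic field $K_5K_7$ contains the element $\phi^2-\zeta_7-\zeta_7^{-1}$ of norm $-29$, and $29<7^2$.

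Finally, the two irreducible quartics take the values $11$ at $-2$ and $-11$ at $4$, respectively, and $11^{1/4}<7^{1/3}$.
\end{proof}

To prove Theorem \ref{thm:main}, \textit{we assume for contradiction that $K\ne E$}, and put
\[T=\min\{\tau(y^2):y\in\co_K\setminus E\}.\]
By Theorem \ref{thm:MS} and Lemma \ref{lem:E},
\begin{equation}\label{eq:T}
T>16/9,\qquad\text{and}\qquad\tau(\alpha)>16/9\ \text{ for all }\alpha\in\co_K^+\setminus E.
\end{equation}
If $y$ attains the minimum $T$, then $|\tau(y)|\le\frac12$, as $\tau((y\pm1)^2)\ge T$.

\begin{lemma}\label{lem:pm2}
If $y\in\co_K\setminus E$ and $\tau(y^2)<2T+2$, then $2+y$ and $2-y$ are not both units.
\end{lemma}

\begin{proof}
Otherwise $y^2-4$ is a square by Corollary \ref{cor:cft}, so $y=s+s^{-1}$ for a unit $s\in\co_K\setminus E$. Then $\tau(y^2)=\tau(s^2)+\tau(s^{-2})+2\ge2T+2$.
\end{proof}

\section{The case $E=\Q$}\label{s:4}

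In this section, assume that $E=\Q$. Then $\sqrt2,\sqrt5\notin K$, and $\lambda_1(1)=1$, $\lambda_2(1)=T$. We will need lower bounds for the traces of integers that are allowed to have some negative conjugates. They come from the functions
\begin{align*}
F(s)&=s-0.75\log|s|-0.69\log|s-1|-0.12\log|s-2|-0.21\log|s^2-3s+1|,\\
G(w)&=w-1.27\log|w|-0.31\log|w-1|-0.16\log|w-2|,\\
g(x)&=G\bigl((x-2)(x-3)\bigr)-1.3.
\end{align*}

\begin{lemma}\label{lem:aux}
Wherever they are defined, $F(s)>1.65$ for $s>0$, and $g(x)>0$ for $x\in\R$. Moreover, the functions
\[J_1(x)=F(\tfrac43x)+\tfrac34g(x),\qquad J_2(x)=F(\tfrac12x)+\tfrac38g(x),\qquad J_3(x)=F(x-1)+\tfrac25g(x)\]
exceed $1.65$ for $x<0$, $x<0$, and $x\le-3$, respectively.
\end{lemma}

\begin{proof}
Note that $(x-2)(x-3)\ge-\frac14$. All the polynomials under the logarithms have only real roots, so each of $F,G,J_1,J_2,J_3$ is strictly convex between its singularities. Each minimum in the following table (rounded down) is therefore certified by evaluating the function and its derivative near the indicated point.
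\begin{center}
\begin{tabular}{|c|c|c|c||c|c|c|c|}
\hline
&interval&near&minimum&&interval&near&minimum\\
\hline
$F$&$(0,\phi^{-2})$&$0.223$&$1.656$&$G$&$(0,1)$&$0.641$&$1.474$\\
$F$&$(\phi^{-2},1)$&$0.543$&$1.726$&$G$&$(1,2)$&$1.562$&$1.306$\\
$F$&$(1,2)$&$1.687$&$1.652$&$G$&$(2,\infty)$&$2.537$&$1.320$\\
$F$&$(2,\phi^2)$&$2.228$&$1.731$&$J_1$&$(-\infty,0)$&$-0.54$&$1.71$\\
$F$&$(\phi^2,\infty)$&$3.299$&$1.653$&$J_2$&$(-\infty,0)$&$-0.73$&$1.74$\\
$G$&$[-\frac14,0)$&$-\frac14$&$1.311$&$J_3$&$(-\infty,-3]$&$-3$&$2.04$\\
\hline
\end{tabular}
\end{center}
This proves all the inequalities.
\end{proof}

\begin{lemma}\label{lem:robust}
Let $x\in\co_K\setminus\Q$ and $W=\tau\bigl((x-2)(x-3)\bigr)$.

a) If $s\in\co_K\setminus\Q$ and all conjugates of $s/x$ lie in $(0,\frac43]$, then $\tau(s)+\frac34(W-1.3)>1.65$.

b) If $x$ is a unit times a heavy element and has conjugates of both signs, then $\frac12\tau(x)+\frac38(W-1.3)>1.65$.

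c) If $x$ has no conjugate in $(-3,1]$, then $\tau(x)-1+\frac25(W-1.3)>1.65$.
\end{lemma}

\begin{proof}
Write $x_i=\sigma_i(x)$. Nonzero integers have $\nu\ge1$, and $\sqrt5\notin K$. Thus the average of the $g(x_i)$ is at most $W-1.3$, and for $s\in\co_K\setminus\Q$ the average of the $F(\sigma_i(s))$ is at most $\tau(s)$.

As $F$ increases on $(-\infty,0)$, Lemma \ref{lem:aux} gives $F(\sigma_i(s))+\frac34g(x_i)>1.65$ for all $i$ in a). In c), it gives $F(x_i-1)+\frac25g(x_i)>1.65$. Both parts follow by averaging.

For b), let $L(s)=s-F(s)$. For each $i$ there is $c_i>0$ such that all real $s$ with the same sign as $x_i$ satisfy
\[L(s)<\tfrac12x_i-1.65+\tfrac38g(x_i)+c_i\bigl(|s|-\tfrac12|x_i|\bigr).\]
Indeed, if $x_i>0$, take $c_i=1$. If $x_i<0$, then $L(s)$ is an increasing concave function of $|s|$; bound it by its tangent at $s=x_i/2$ and use $J_2(x_i)>1.65$.

Now write $x=u\alpha$ with $\alpha$ heavy, and let $t_i=c_i|\sigma_i(u)|$. Choose a nonzero $z\in\co_K$ with $\tau_t(z^2)\le\frac12\tau_t(\alpha)$. The integer $uz^2$ has the same signature as $x$, so it is irrational. Substitute $s=\sigma_i(uz^2)$ and average over $i$. The left-hand side has nonnegative average, while the last term has nonpositive average, and b) follows.
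\end{proof}

For $x\in K$, let $\psi(x)=\tau((x-1)^2)$. We call a nonunit $x\in\co_K\setminus\Q$ \textit{small} if
\[\text{(i) } T>2 \text{ and } \psi(x)\le T+2,\quad\text{or (ii) } \psi(x)\le\tfrac{10}3,\quad\text{or (iii) } \psi(x)\le4 \text{ and } 2\le\tau(x)\le\tfrac52.\]
When $x=u(a^2+ab+b^2)$ is a unit times a hexagonal element, we put $c=-a-b$ and
\[(z_1,z_2,z_3)=(-ubc,-uca,-uab),\qquad (s_1,s_2,s_3)=(ua^2,ub^2,uc^2).\]
Then $s_k=x-z_k$, all conjugates of $s_k/x$ lie in $(0,\frac43]$, and
\begin{equation}\label{eq:z}
\sum z_k=x,\qquad\sum z_k^2=x^2,\qquad\sum(z_k-1)^2=(x-1)^2+2.
\end{equation}

\begin{lemma}\label{lem:small}
Every small $x$ is a unit times a hexagonal element. If moreover $\psi(x)<3T-2$, then $x=s+s^{-1}-1$ for a unit $s$, and $2\psi(x)-\tau(x)>5.85$.
\end{lemma}

\begin{proof}
Write $\psi=\psi(x)$ and $\mu=\tau(x)$, so that $\tau(x^2)=\psi+2\mu-1$ and $W=\psi-3\mu+5$. In all three cases we have $\psi\le\max(4,T+2)$ and $\mu\le\frac52$; in (i) and (ii), the latter follows from $T\le\tau((x-2)^2)=\psi-2\mu+3$. Further, $x$ is not totally negative, for then $\psi\ge T+3$.

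Write $x=u\alpha$ with $u$ a unit and $\alpha\in\co_K^+$, and suppose that $\alpha$ is decomposable or heavy. If $x$ were totally positive, we would get $\mu>1+\frac{16}9$ or $\mu\ge\frac12(1+3T)$, contrary to $\mu\le\frac52$. So $x$ has conjugates of both signs.

If $\alpha$ is decomposable, then $x=s+s'$ with irrational integers $s,s'$ whose product is totally positive. Hence
\[\psi=\tau((s-1)^2)+\tau((s'-1)^2)+2\tau(ss')-1\ge2T+1>\max(4,T+2),\]
a contradiction. If $\alpha$ is heavy, then \eqref{eq:twice} gives $\tau(x^2)\ge1+3T$. This inequality and Lemma \ref{lem:robust}b) read
\[\psi+2\mu\ge3T+2,\qquad3\psi-5\mu>2.1.\]
The second one excludes (iii). Together they give $11\psi>15T+14.2$, which excludes (i) and (ii). Thus $\alpha$ is hexagonal by Proposition \ref{prop:structure}b).

Now assume that $\psi+2<3T$. By \eqref{eq:z}, some $z_k$ is rational, say $z_1$. The other two are irrational, since $z_1z_2+z_2z_3+z_3z_1=0$ and $x\notin\Q$. Hence $(z_1-1)^2\le\psi+2-2T<4$, and so $z_1\in\{1,2\}$.

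If $z_1=2$, then one of $b,c$ is a unit by Proposition \ref{prop:structure}c), and the other is divisible by $2$. So one of $z_2,z_3$ equals $2z$ with $z\in\co_K\setminus\Q$. As $\tau((2z-1)^2)=2\tau(z^2)+2\tau((z-1)^2)-1\ge4T-1$, we get $\psi+2\ge5T$, a contradiction.

Therefore $z_1=1$, $s_2s_3=1$, and $x=s_2+s_2^{-1}-1$. The last assertion is now Lemma \ref{lem:robust}c).
\end{proof}

\begin{prop}\label{prop:psi}
We have $T\le2$, and $\psi(x)>\frac{10}3$ for every nonunit $x\in\co_K\setminus\Q$.
\end{prop}

\begin{proof}
Choose an irrational nonunit $x$ with the least $\psi=\psi(x)$, and let $\mu=\tau(x)$. Applying Lemma \ref{lem:pm2} to an element attaining $T$, we see that $\psi\le T+2$.

Suppose that $T>2$ or $\psi\le\frac{10}3$. Then $x$ is small, and $\psi<3T-2$ by \eqref{eq:T}. So $x=s+s^{-1}-1$ and $2\psi-\mu>5.85$. Consider
\[s(3-s)(3-s^{-1})=(3-s)(3s-1)=(s+1)^2-4(s-1)^2.\]
If this were a unit, Corollary \ref{cor:cft} would place all conjugates of $s$ in $(\frac13,3)$, and then $s-2\in E=\Q$. Thus, exchanging $s$ and $s^{-1}$ if necessary, we may assume that $3-s$ is a nonunit. As $(s-2)^2+(s^{-1}-2)^2=(x-1)^2+2$, the minimality of $\psi$ yields
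\[\psi\le\psi(3-s)=\tau((s-2)^2)\le\psi+2-T.\]
Hence $T\le2$, and so $\psi\le\frac{10}3$. But $x^2=1+(s-1)^2+(s^{-1}-1)^2$ gives $\psi+2\mu\ge2T+2>5.5$. Together with $2\psi-\mu>5.85$, this implies $5\psi>17.2$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:Q}
The case $E=\Q$ is impossible.
\end{theorem}

\begin{proof}
Consider the finite set
\[\cS=\{y\in\co_K\setminus\Q:\ \tau(y^2-y)\le\tfrac32,\ \tau(y)\le\tfrac12\}.\]
By \eqref{eq:T}, its elements satisfy
\begin{equation}\label{eq:box}
\tau(y^2)\le2,\qquad0\le\tau(y)\le\tfrac12.
\end{equation}
Let $y$ be any irrational integer satisfying \eqref{eq:box}. Then $\psi(2-y)\le3$, so $2-y$ is a unit by Proposition \ref{prop:psi}. By Lemma \ref{lem:pm2}, $x=2+y$ is a nonunit, and it is small by (iii). Since $2\psi(x)-\tau(x)=2\tau(y^2)+3\tau(y)\le5.5$, Lemma \ref{lem:small} shows that $x=u(a^2+ab+b^2)$ and $\psi(x)\ge3T-2$.

This applies to an element $y$ attaining $T$, with its sign chosen so that $\tau(y)\ge0$. For it, the last inequality says that $T-\tau(y)\le\frac32$. Thus $\cS$ is nonempty.

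Now let $y\in\cS$. We claim that $x=2+y$ is totally positive. If not, then $x$ has conjugates of both signs, so the $s_k$ are irrational. As $W=\tau(y^2-y)\le\frac32$, Lemma \ref{lem:robust}a) gives $\tau(s_k)>\frac32$. The three integers $y_k=1-z_k=s_k-1-y$ therefore have $\tau(y_k)>0$. Their sum is $1-y$, so also $\tau(y_k)<1$, and they are irrational. By \eqref{eq:z},
\[\sum_k(1+y_k)^2=y^2+8.\]
Hence $\psi(2-y_k)\le\psi(2+y_k)\le\frac{10}3$ for some $k$. Both $2\pm y_k$ are then units by Proposition \ref{prop:psi}, contrary to Lemma \ref{lem:pm2}. This proves the claim.

We may now take $u=1$. As $\tau(a^2+b^2+c^2)=2\tau(x)\le5<3T$ and $x\notin\Q$, exactly one of $a,b,c$ is rational. Its square is at most $5-2T<4$, so it equals $\pm1$. Thus $x=y'^2-y'+1$ for an irrational integer $y'$ with $\tau(y'^2-y')\le\frac32$. Replacing $y'$ by $1-y'$ if necessary, we get
\[y=f(y'),\qquad\text{where } y'\in\cS\ \text{ and }\ f(X)=X^2-X-1.\]

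So $\cS\subset f(\cS)$, and $f$ permutes the finite set $\cS$. All conjugates of elements of $\cS$ are thus at least $\min f=-\frac54$. Let $M$ be the largest of them. Then $f(M)\le M$, while $M\le\max(f(-\frac54),f(M))$ by convexity. Either $M=f(M)$, and then $\sqrt2\in K$; or $M\le f(-\frac54)=\frac{29}{16}$, and then $\cS\subset E$. Both contradict $E=\Q$.
\end{proof}

\section{Fifth and seventh roots of unity}\label{s:5}

In this section, let $E=K_p$ with $p\in\{5,7\}$, and let $e=(p-1)/2$ be its degree. The ring $\co_E$ is a principal ideal domain. As $E$ has a universal $\Z$-form, Proposition \ref{prop:structure} holds for $E$ as well as for $K$. The elements $\omega_j=\zeta_p^j+\zeta_p^{-j}$, $1\le j\le e$, satisfy $\sum\omega_j=-1$ and $\sum\omega_j^2=p-2$.

\begin{lemma}\label{lem:cover}
Let $t$ be a weight, let $a\in\co_K$, and let $w\in K\otimes\R$ lie in the real span of $Ea$. Then $q_t(w-\beta a)\le\frac{p-1}6q_t(a)$ for some $\beta\in\co_E$.
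\end{lemma}

\begin{proof}
The vectors $a_0=a$ and $a_j=\omega_ja$ have sum $0$, and $\sum q_t(a_j)=(p-1)q_t(a)$. If $w=\sum\theta_ja_j$, then also $w=\sum(\theta_j+U)a_j$ for all real $U$. Round each coefficient up or down, independently at random and with mean error zero. The expected value of $q_t$ at the error is $\sum f_j(1-f_j)q_t(a_j)$, where $f_j$ is the fractional part of $\theta_j+U$. Its average over $U\in[0,1]$ is $\frac{p-1}6q_t(a)$.
\end{proof}

For $x\in K$, let $x^\flat=\Tr_{K/E}(x)/[K:E]$ and $\var(x)=((x-x^\flat)^2)^\flat$. If $x\notin E$, then $\var(x)$ is a totally positive element of $E$. For $z,\beta\in E$ we have $\tau((zx-\beta)^2)=\tau(z^2\var(x))+\tau((zx^\flat-\beta)^2)$. Hence Lemma \ref{lem:cover} gives
\begin{equation}\label{eq:var}
T\le\tau(z^2\var(x))+\tfrac{p-1}6\qquad\text{for } x\in\co_K\setminus E \text{ and } 0\ne z\in\co_E.
\end{equation}

\begin{lemma}\label{lem:prim}
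Let $\delta\in\co_E$ be a nonzero nonunit. If $x\in\co_E+\delta\co_K$ and $x\notin E$, then $\tau(x^2)\ge3(T-1)$.
\end{lemma}

\begin{proof}
Write $x=\beta+\delta w$. By Proposition \ref{prop:structure}d) for $E$, with the weight $\var(w)$, there is a nonzero $z\in\co_E$ such that $\tau(x^2)\ge\tau(\delta^2\var(w))\ge3\tau(z^2\var(w))$. Now apply \eqref{eq:var}.
\end{proof}

Let $H_j(a,b)=a^2-\omega_jab+b^2$. Call $a,b\in\co_K$ \textit{independent} if they are linearly independent over $E$, and put
\[h=\min\{\nu(H_j(a,b)):\ 1\le j\le e,\ a,b\in\co_K\text{ independent}\}.\]
The key observation is that the forms $H_j$ take values of smaller norm than $a^2+ab+b^2$ does.

\begin{lemma}\label{lem:A2}
If $a,b$ are independent, then $\nu(a^2+ab+b^2)>h$.
\end{lemma}

\begin{proof}
Let $\alpha=a^2+ab+b^2$, $c=-a-b$, and $P=abc$. Reducing $X^p$ modulo $X^3-\alpha X-P$, we find that $\prod_jH_j(a,b)=(a^p-b^p)/(a-b)$ equals $\alpha^2-Pc$ for $p=5$, and $\alpha^3+P^2-2\alpha Pc$ for $p=7$. Hence
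\[\prod_{j=1}^eH_j(a,b)H_j(b,c)H_j(c,a)=\begin{cases}\alpha^6-\alpha^3P^2-P^4&\text{if }p=5,\\ \alpha^9-\alpha^6P^2-9\alpha^3P^4+P^6&\text{if }p=7.\end{cases}\]
In every embedding we have $0<P^2<\alpha^3$ by \eqref{eq:hex}, so the product is less than $\alpha^{3e}$. As $a,b,c$ are pairwise independent, each of its $3e$ totally positive factors has $\nu\ge h$.
\end{proof}

\begin{prop}\label{prop:old}
If $\alpha\in\co_K^+$ and $\nu(\alpha)\le h$, then $\alpha=\delta u^2$ with $\delta\in\co_E^+$ and a unit $u\in\co_K$. Consequently, every $x\in\co_K$ with $\nu(x)\le h$ is an element of $\co_E$ times a unit.
\end{prop}

\begin{proof}
Write $\alpha$ as in \eqref{eq:rep}. It suffices to show that the $v_i$ are proportional over $E$. Indeed, they then generate a module $\co_Ez$ with $z\in\co_K$, so $\alpha\in\co_E^+z^2$. If $z$ is not a unit, we apply induction on the norm to a totally positive associate of $z$.

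Suppose that the $v_i$ are not proportional over $E$. Let $t$ be the positive multiple of $1/\alpha$ with $\lambda_1(t)=1$, and write $q=q_t$. By the AM--GM inequality, $\tau_t(\beta)/\tau_t(\alpha)\ge\nu(\beta)/\nu(\alpha)$ for all $\beta\in\co_K^+$. Apply this to $H_j(a,b)$, and to $a^2\pm ab+b^2$ using Lemma \ref{lem:A2}. For all independent $a,b$ we obtain
\begin{equation}\label{eq:upper}
\tau_t(\alpha)\le\tau_t(H_j(a,b)),\qquad\tau_t(\alpha)<q(a)+q(b).
\end{equation}

\textbf{Case $r\le5$.} The first shape in Lemma \ref{lem:five} is excluded by our assumption, the second by \eqref{eq:upper}, and the third by Lemma \ref{lem:A2}. So $2\alpha=y_1^2+\dots+y_k^2$ with $k\ge4$, $y_j\ne0$, and $\sum y_j\in2\co_K$. Let $a$ be a shortest of the $y_j$, so that $q(a)\le\frac12\tau_t(\alpha)$. Not all $y_j$ lie in $Ea$, since they span the same $\Q$-space as the $v_i$.

If two of them lie outside $Ea$, and $b$ is the shorter one, then $2\tau_t(\alpha)\ge2q(a)+2q(b)$. If only one does, then all the integers $b=\frac12\sum\pm y_j$ lie outside $Ea$, and the average of $q(b)$ over the signs is $\frac12\tau_t(\alpha)$. Both contradict \eqref{eq:upper}.

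\textbf{Case $r\ge6$.} Take $a\in\co_K$ with $q(a)=1$, and let $\lambda\ge1$ be the minimum of $q$ on $\co_K\setminus Ea$. Let $V$ be the minimum of the projection of $\co_K$ to the orthogonal complement of $Ea$. The projections of the $v_i$ generate a lattice of rank at least $r-e\ge3$, so $\tau_t(\alpha)\ge2V$ by Lemma \ref{lem:lattice}.

Choose $j$ with $q(\omega_ja)\ge(p-2)/e$. We have $\tau_t(H_j(a,b))=q(b-\frac12\omega_ja)+1-\frac14q(\omega_ja)$. Take $b$ whose projection attains $V$, and adjust it modulo $\co_Ea$ by Lemma \ref{lem:cover}. Then
\[2V\le\tau_t(\alpha)\le\tau_t(H_j(a,b))\le V+\frac{p-1}6+1-\frac{p-2}{4e}\le V+\frac{19}{12}.\]
Hence $\tau_t(\alpha)\le\frac{19}6$.

On the other hand, the fourth minimum of $\sum\Z v_i$ is at least $\lambda$, as $e\le3$. So Lemma \ref{lem:lattice}a) gives $\tau_t(\alpha)\ge\chi(\lambda)$, where $\chi(s)=\kappa_rs^{1-3/r}$. This function is increasing and concave, $\chi(1)\ge2$, and
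\[\chi(\tfrac{13}6)\ge\min\bigl(2.16\,(\tfrac{13}6)^{1/2},\ 2.13\,(\tfrac{13}6)^{4/7},\ 2\,(\tfrac{13}6)^{5/8}\bigr)>3.17>\tfrac{19}6.\]
Thus $\lambda<\frac{13}6$, and concavity yields $\tau_t(\alpha)\ge\chi(\lambda)\ge1+\lambda$. This contradicts \eqref{eq:upper}.
\end{proof}

\begin{corollary}\label{cor:h}
We have $h^2<T+6$.
\end{corollary}

\begin{proof}
Let $y$ attain $T$. Then $\nu(2\pm y)^2\le\tau((2\pm y)^2)\le T+6$. If $T+6\le h^2$, then each of $2\pm y$ is a unit times some $\delta\in\co_E$. As $T<3(T-1)$, Lemma \ref{lem:prim} shows that $\delta$ is a unit. This contradicts Lemma \ref{lem:pm2}.
\end{proof}

We now apply Proposition \ref{prop:old} to a value $H_j(a,b)$ attaining $h$. After dividing $a$ and $b$ by a unit, we have
\[H_j(a,b)=\gamma\in\co_E^+,\qquad N:=\Nr_{E/\Q}(\gamma)=h^e.\]
Scaling by units of $E$, we may replace $\gamma$ by any totally positive generator of $\gamma\co_E$. Put
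\[\zeta=\zeta_p^j,\qquad\omega=\omega_j,\qquad\varpi=4-\omega^2,\qquad\rho=\gamma/\varpi.\]
Here $\varpi$ generates the prime of $E$ above $p$, with $\Nr_{E/\Q}(\varpi)=p$ and $\tau(1/\varpi)=(p+1)/12$. The element $\eta=a-\zeta b\in K(\zeta)$ satisfies $\eta\bar\eta=\gamma$. For $k\in\Z/p\Z$, define
\[x_k=\frac{\zeta^k\eta-\zeta^{-k}\bar\eta}{\zeta-\zeta^{-1}}\in\co_K.\]
Any two of the $x_k$ form an $\co_E$-basis of $\co_Ea+\co_Eb$, since $(\zeta^m-\zeta^{-m})/(\zeta-\zeta^{-1})$ is a unit for $p\nmid m$. In particular, they are all nonzero, and at most one lies in $E$. Further,
\begin{equation}\label{eq:xk}
x_k^2-\omega x_kx_{k+1}+x_{k+1}^2=\gamma,\qquad\sum_kx_k^2=2p\rho.
\end{equation}
In each embedding, the $x_k$ are the numbers $2\sqrt\rho\cos(\theta+2\pi k/p)$, in some order and for some real $\theta$. Therefore
\begin{equation}\label{eq:cheb}
\prod_k(X-x_k)=Z_+^p+Z_-^p-2\rho^{p/2}\cos p\theta,\qquad\text{where } Z_++Z_-=X,\ Z_+Z_-=\rho.
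\end{equation}

\begin{lemma}\label{lem:list}
We have $N\in\{1,4,5,9\}$ if $p=5$, and $N\in\{1,7,8,13,27,29\}$ if $p=7$.
\end{lemma}

\begin{proof}
The discriminant of $E$ is $5$ or $49$. By the values of Hermite's constants, for each totally positive $\delta\in E$ there is a nonzero $z\in\co_E$ with $\tau(z^2\delta)\le C\nu(\delta)$, where $C=\sqrt{5/3}$ for $p=5$ and $C=98^{1/3}/3$ for $p=7$.

If no $x_k$ lies in $E$, apply this to $\delta=\rho$ and average $\tau((zx_k)^2)$ over $k$. By \eqref{eq:xk}, we get $T\le2Ch/p^{1/e}$.

If $x_k\in E$, then $x_{k+1}-\frac12\omega x_k\notin E$ has square $\gamma-\frac14\varpi x_k^2\in E$. This square is thus $\var(x_{k+1})$, and it has $\nu\le h-\frac14p^{1/e}$. By \eqref{eq:var}, we get $T\le C(h-\frac14p^{1/e})+\frac{p-1}6$.

In both cases, $T\le1.3h$ for $p=5$, and $T\le1.61h+0.27$ for $p=7$. Corollary \ref{cor:h} now gives $N<11$ and $N<41$, respectively. The listed numbers are the norms of ideals of $\co_E$ in these ranges.
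\end{proof}

\begin{theorem}\label{thm:p}
The cases $E=K_5$ and $E=K_7$ are impossible.
\end{theorem}

\begin{proof}
We go through the values in Lemma \ref{lem:list}.

\medskip
\textbf{Case $N=1$ or $N=p$.} If $\gamma=1$, then \eqref{eq:xk} gives $(p-1)T\le p(p+1)/6$, contrary to $T>16/9$. If $\gamma=\varpi$, then $\rho=1$, so all the $x_k$ have house at most $2$ and lie in $E$, which is false.

\medskip
\textbf{Case $N=4$.} Take $\gamma=2$, and let $A=\omega^{-2}\prod_kx_k$ and $B=\eta^5+\bar\eta^5$. Both lie in $\co_K$. From $\prod_kx_k=(\eta^5-\bar\eta^5)/(\zeta-\zeta^{-1})^5$ and $\varpi^2=5\omega^{-2}$, we get
\[25\varpi A^2+B^2=128.\]
The conjugates of $\varpi$ are $(5\pm\sqrt5)/2$, so $\house{A}<2$. Hence $A\in E$ and $\pm A\in\{1,\phi,\phi^{-1}\}$. As $\varpi A^2$ has house at most $128/25$, it must equal $(5\pm\sqrt5)/2$. Thus
\[B^2=\frac{131\mp25\sqrt5}2=\Bigl(\frac{7\mp\sqrt5}2\Bigr)^2\cdot\frac{11\pm\sqrt5}2.\]
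The last factor is the discriminant of $X^2-\frac{1\pm\sqrt5}2X-1$. So $K$ contains a root of this polynomial, which divides $X^4-X^3-3X^2+X+1$. This contradicts Lemma \ref{lem:E}.

\medskip
\textbf{Case $N=8$ or $N=29$.} Here $\gamma$ is a prime of $E$ that splits in the principal ideal domain $\Z[\zeta_7]$. So we may take $\gamma=\beta\bar\beta$ with $\beta\in\Z[\zeta_7]$. Define nonzero integers $x_k'$ in the same way as $x_k$, with $\eta\bar\beta$ in place of $\eta$. Formula \eqref{eq:cheb} at $X=0$, with $\gamma^2/\varpi$ in place of $\rho$, shows that some $k$ satisfies
\[\nu(x_k')\le2^{1/7}\,7^{-1/6}\,h<h.\]
By Proposition \ref{prop:old}, this $x_k'$ is a unit times an element of $\co_E$ of absolute norm less than $N$. So it is coprime to $\gamma$.

However, a prime ideal of $K(\zeta)$ dividing both $\eta$ and $\beta$ would divide $\eta\bar\beta$ and $\bar\eta\beta$, and hence also $x_k'$, as it does not lie above $7$. Thus $\eta$ is coprime to $\beta$. By symmetry it is coprime to $\bar\beta$, which is absurd as $\eta\bar\eta=\beta\bar\beta$.

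\medskip
\textbf{Case $N=9$, $13$, or $27$.} For $N=9$ and $27$, take $\gamma=3$. The three primes of $K_7$ of norm $13$ are generated by the elements $\omega_i^2+1$, while $\omega_i^2+\omega_i+1$ has norm $7$. So for $N=13$ we may take $\rho=(\omega_i^2+1)/(\omega_i^2+\omega_i+1)$ for some $i$. Let $N_k=\nu(x_k^2-4)^e$. We will establish the following incompatible bounds for $\prod_kN_k$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$p$&$N$&conjugates of $\rho$ (rounded)&upper bound&lower bound\\
\hline
$5$&$9$&$0.8292,\ 2.1708$&$6400$&$5\cdot9^4=32805$\\
$7$&$13$&$0.6720,\ 1.5910,\ 1.7370$&$1.2\cdot10^7$&$7\cdot13^6>3.3\cdot10^7$\\
$7$&$27$&$0.7891,\ 1.2270,\ 3.9840$&$2.2\cdot10^8$&$7\cdot13^3\cdot27^3>3\cdot10^8$\\
\hline
\end{tabular}
\end{center}
By \eqref{eq:cheb} at $X=\pm2$, in each embedding we have
\[\prod_k(4-x_k^2)=D^2-4\rho^p\cos^2p\theta,\qquad D=(1+\sqrt{1-\rho})^p+(1-\sqrt{1-\rho})^p.\]
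If $\rho\ge1$, then $0\le D^2\le4\rho^p$, and the absolute value of the product is at most $4\rho^p$. If $\rho<1$, then $D^2\ge4\rho^p$, and it is at most $D^2$. Multiplying over the conjugates of $\rho$ gives the upper bounds.

For the lower bounds, note that some conjugate of $\rho$ is less than $1$. So $x_k^2-4$ has a negative conjugate, and it is a nonzero nonunit by Corollary \ref{cor:cft}. Suppose that $N_k<N$. By Proposition \ref{prop:old}, one of $x_k\pm2$ is then divisible by a prime $\delta\in\co_E$ of absolute norm at most $N_k$. This prime is not $2$, for otherwise $N_k\ge4^e>N$. Up to units, it is therefore $\varpi$, or one of the three primes above $13$ when $N=27$.

The lower bounds follow once we show that each such $\delta$ occurs for at most one $k$. If it occurs twice, then two of the $x_k$ lie in $\co_E+\delta\co_K$, and hence all of them do.

For $\delta=\varpi$, we have $\omega\equiv2$ and $\gamma\equiv(x_1-x_0)^2\pmod\varpi$ by \eqref{eq:xk}. So $\gamma$ is a nonzero square in $\co_E/\varpi\co_E=\mathbb F_p$, and $N\equiv\gamma^e\equiv1\pmod\varpi$. But $N\equiv-1\pmod p$ in all three cases.

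For $\delta$ above $13$ and $N=27$, Corollary \ref{cor:h} gives $T>3$. By Lemma \ref{lem:prim}, at least six of the $x_k$ have $\tau(x_k^2)>6$. But $\sum_k\tau(x_k^2)=28$ by \eqref{eq:xk}. This final contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K\ne\Q$ satisfy b). By Lemma \ref{lem:E}, the subfield $E$ is $\Q$, $K_5=\Q(\sqrt5)$, or $K_7$. Theorems \ref{thm:Q} and \ref{thm:p} show that the assumption $K\ne E$ leads to a contradiction in each case. Hence $K=E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
The three fields have the stated property by \cite[Theorem 1.1]{KY3}. Conversely, let $\alpha\in\co_K^+$ and $2\alpha=y_1^2+\dots+y_k^2$. Then $(\sum y_j)^2\in2\co_K$. As $2$ is unramified, $\sum y_j=2z$ for some $z\in\co_K$. Thus $\alpha$ is the value at $(z,y_2,\dots,y_k)$ of
\[\tfrac12\bigl((2X_1-X_2-\dots-X_k)^2+X_2^2+\dots+X_k^2\bigr),\]
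which is a $\Z$-form. So $K$ satisfies condition b) of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{KKOY}

\bibitem[Bl]{Bl} H. F. Blichfeldt, \textit{A new principle in the geometry of numbers, with some applications}, Trans. Amer. Math. Soc. 15 (1914), 227--235.

\bibitem[KKL]{KKL} V. Kala, D. Kim, S. H. Lee, \textit{Universality lifting from a general base field}, arXiv:2407.20781.

\bibitem[KKOY]{KKOY} V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, \textit{Kitaoka's Conjecture on universal quadratic forms is true}, arXiv:2611.37744.

\bibitem[KY1]{KY1} V. Kala, P. Yatsyna, \textit{Lifting problem for universal quadratic forms}, Adv. Math. 377 (2021), 107497.

\bibitem[KY2]{KY2} V. Kala, P. Yatsyna, \textit{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. 55 (2023), 854--864.

\bibitem[KY3]{KY3} V. Kala, P. Yatsyna, \textit{Even better sums of squares over quintic and cyclotomic fields}, arXiv preprint (2024).

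\bibitem[KL]{KL} D. Kim, S. H. Lee, \textit{Lifting problem for universal quadratic forms over totally real cubic number fields}, arXiv:2307.07118.

\bibitem[Ki]{Ki} Y. Kitaoka, \textit{Arithmetic of quadratic forms}, Cambridge University Press, 1993.

\bibitem[Ko]{Ko} C. Ko, \textit{On the representation of a quadratic form as a sum of squares of linear forms}, Quart. J. Math. 8 (1937), 81--98.

\bibitem[Ma]{Ma} H. Maa{\ss}, \textit{\"Uber die Darstellung total positiver Zahlen des K\"orpers $R(\sqrt5)$ als Summe von drei Quadraten}, Abh. Math. Sem. Univ. Hamburg 14 (1941), 185--191.

\bibitem[Mar]{Mar} J. Martinet, \textit{Perfect lattices in Euclidean spaces}, Springer, 2003.

\bibitem[MS]{MS} J. McKee, C. Smyth, \textit{Salem numbers of trace $-2$ and traces of totally positive algebraic integers}, Algorithmic Number Theory, Lecture Notes in Comput. Sci. 3076, Springer, 2004, 327--337.

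\bibitem[Si]{Si} C. L. Siegel, \textit{Sums of $m$th powers of algebraic integers}, Ann. of Math. 46 (1945), 313--339.

\bibitem[Sm]{Sm} C. J. Smyth, \textit{The mean values of totally real algebraic integers}, Math. Comp. 42 (1984), 663--681.

\end{thebibliography}

\end{document}
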